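# The Minimum Circuit Size Problem is not in P unless FPT = W[1]

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic Turing reduction from $k$-Clique to the Minimum Circuit Size Problem (MCSP) for total, single-output functions and unrestricted circuits of fan-in two. On graphs with $M$ vertices it runs in time $2^{O(2^k)}M^{O(1)}$. Hence MCSP is not in P unless FPT = W[1]. The result holds over the full binary basis and over the De Morgan basis, whether or not negations are counted. The main tool is a gate-elimination theorem that packs several outputs into one while controlling circuit size up to an additive constant.

## 1. Introduction

MCSP asks, given the $N$-bit truth table of a total Boolean function $f$ and an integer $s$, whether the circuit complexity $C(f)$ is at most $s$.

### Previous results

The known evidence that MCSP itself is hard is cryptographic in nature.

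- MCSP is not in P if one-way functions exist [RR97, KC00].
- It is hard for statistical zero knowledge under randomized reductions [AD17].
- It is NP-hard under quasipolynomial-time reductions, assuming subexponentially secure non-interactive witness-indistinguishable proofs and unproved circuit lower bounds [HI25].

Unconditional reductions from SAT are known for variants of the problem.

- The multi-output version [ILO20] and the partial-function version [Hir22] are NP-hard under randomized reductions.
- SAT reduces to the version with random oracle gates [Ila23].
- Hardness under the Exponential Time Hypothesis (ETH) was proved for circuits computing partial functions [Ila20], for formulas [Ila21], and for branching programs computing partial functions [GR24].

Carmosino, Dang and Jackman [CDJ26] call ETH-hardness of total MCSP "a major open problem", and they rule out one natural approach to it.

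ETH was refuted in October 2026 by algorithms of OpenAI and Anthropic (see [MIT26]), so the question now needs a weaker hypothesis. The classical hypothesis FPT ≠ W[1], which ETH implied, remains open (see [Mol26]). So does Szeider's *$q\times q$ Clique Hypothesis* (see [MIT26, §3]; the problem is from [LMS18]). It says that no $2^{o(q\log q)}$-time algorithm decides whether a graph on $[q]\times[q]$ has a clique with one vertex in each row.

### New results

All our results hold for each of three size measures:

1. the number of gates over the full binary basis;
2. the number of $\wedge,\vee$ gates over $\{\wedge,\vee,\neg\}$;
3. the number of all gates over $\{\wedge,\vee,\neg\}$.

**Theorem 1.** Fix an integer $\Delta\ge1$. There is a deterministic algorithm that takes a graph $G$ with $M$ vertices and an integer $3\le k\le M$, and runs in time $(M\cdot 2^{2^k})^{O(\Delta)}$. It outputs an integer $\theta$ and the truth tables of two total single-output functions $h$ and $F$ such that:

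- if $G$ has a $k$-clique, then $C(F)\le C(h)+\theta$;
- otherwise, $C(F)\ge C(h)+\theta+\Delta$.

The running time is polynomial in $M$ when $k\le\log\log M$.

**Corollary 2.**

- **(a)** If FPT ≠ W[1], then MCSP is not in P. Moreover, no polynomial-time algorithm approximates $C(f)$ within an additive constant.
- **(b)** Under the $q\times q$ Clique Hypothesis, MCSP has no $N^{o(\log\log N)}$-time algorithm.

To our knowledge, this is the first proof that MCSP is not in P from a standard worst-case hypothesis about an NP-complete problem, with no further assumption. We do not prove NP-hardness.

### Method

We start from the idea of Ilango [Ila20] and of Glinskih and Riazanov [GR24]. At the smallest conceivable size, a device reads each variable once, and its structure is then rigid enough to encode a combinatorial witness.

We apply this idea to the gates that must be *added* to an unknown optimal circuit for a function $h$. We never need to understand that circuit, because an MCSP oracle supplies $C(h)$. There are three steps.

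- Section 3 encodes Clique as the existence of a read-once extension of a partial function on $n$ variables.
- Section 4 replaces the partial function by $O(n)$ total functions. The function $h$ stores its domain. Declaring the gates of an auxiliary circuit to be outputs is an idea from [ILO20]. Using the oracle to subtract the cost of an auxiliary function is in the spirit of [ILO20, Ila21].
- Section 5 packs these outputs into a single function using only $O(n)$ new variables. A circuit either reads almost all the new variables once, in a pattern that exposes the packed functions, or pays for extra gates. The structure of read-once added variables was also studied in [CDJ26].

The proof of Theorem 1 is self-contained.

## 2. Circuits and gate elimination

We treat the three measures together. The *nodes* of a circuit are its input variables and its binary gates. Each of the two wires entering a gate reads a node, positively or negatively. Each output also reads a node, positively or negatively, and that node is an *output node*. The *fan-out* of a node is the number of wires from it to gates. A node is *negated* if some wire or output reads it negatively.

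In measure 1 the gates are arbitrary. In measures 2 and 3 they are $\wedge$ or $\vee$. The size is the number of gates, plus, in measure 3, the number of negated nodes. This agrees with the usual definitions for every function that depends on at least two variables.

For a family $\mathcal F$ of nonconstant functions, $C(\mathcal F)$ is the least size of a circuit with an output for each member. A *read-once formula* is a tree of arbitrary binary gates in which each variable occurs at most once. It is *monotone* if it uses only $\wedge$ and $\vee$, without negations.

Suppose we fix some input nodes to constants, and the outputs we keep remain nonconstant. A gate with a constant argument computes a constant or a literal of its other argument. We delete such gates in topological order and redirect whatever reads them.

**Each deletion lowers the size by at least one.** In measure 3, the deleted gate is constant or equal to its other argument. So another node becomes newly negated only if the deleted gate was negated.

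Let $U$ be a set of input nodes. A node is *$U$-pure* if every input node with a path to it lies in $U$; paths of length zero count. A gate is *touched* if it reads a $U$-pure node. Fixing $U$ to constants deletes every touched gate.

**Lemma 3.** Suppose every gate has a path to an output node, and no output node is $U$-pure. Then the number of touched gates is at least the total fan-out of $U$.

*Proof.* Let $d$ be that total fan-out, $z$ the number of pure gates, and $z'$ the number of other touched gates. Every pure gate has fan-out at least one, so at least $d+z$ wires leave pure nodes. The number of these wires is exactly $2z+z'$. Hence $z+z'\ge d$. ∎

## 3. From Clique to read-once extension

Call a partial function $\gamma:\{0,1\}^n\to\{0,1,*\}$ *sensitive* if, for each $i$, its domain contains two points that differ only in coordinate $i$ and have different values.

**Proposition 4.** Given $G$ and $k$ as in Theorem 1, put $n=6\lceil\log_2M\rceil+2^{k+1}$. In time $2^{O(n)}$ one can construct a sensitive partial function $\gamma$ on $n$ variables such that:

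- **(Yes)** if $G$ has a $k$-clique, some monotone read-once formula agrees with $\gamma$;
- **(No)** otherwise, no read-once formula agrees with $\gamma$.

### 3.1 Cliques as labelings

Put $r=\lceil\log_2M\rceil$ and $d=6r$. Identify the vertices with distinct elements of $\mathbb F_{2^r}$, and identify this field linearly with $\mathbb F_2^r$. Choose distinct field elements $\omega_1,\dots,\omega_k$. Define
$$E_j(v)=(w,\overline w)\in\{0,1\}^d,\qquad\text{where } w=(v,\ \omega_jv,\ \omega_j^2v)$$
and $\overline w$ is the bitwise complement of $w$.

In this section, $J$ ranges over the subsets of $[k]$ of size 1 or 3. Let $A_J$ be the set of strings $\bigoplus_{j\in J}E_j(v_j)$, where $(v_j)_{j\in J}$ ranges over tuples of distinct, pairwise adjacent vertices. Since $|J|$ is odd, the second half of each such string is the complement of the first. So its weight is $d/2$.

A *labeling* is a map $\lambda:[d]\to\{0,1\}^k$. Let $T_J\in\{0,1\}^d$ be the string whose $i$th bit is $\bigoplus_{j\in J}\lambda(i)_j$. Call $\lambda$ *good* if $T_J\in A_J$ for all $J$.

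A good labeling exists if and only if $G$ has a $k$-clique. Given a clique $v_1,\dots,v_k$, define $\lambda$ by $T_{\{j\}}=E_j(v_j)$; this labeling is good. Conversely, a good labeling has $T_{\{j\}}=E_j(v_j)$ for some vertices $v_j$. For $|J|=3$, the map $(v_j)_{j\in J}\mapsto\bigoplus_{j\in J}E_j(v_j)$ is injective, because a Vandermonde matrix is invertible. So every three of the $v_j$ form a triangle.

### 3.2 The partial function

The variables are $x_1,\dots,x_d$, together with $y_c$ and $z_c$ for $c\in\{0,1\}^k$. For $\varepsilon\in\{0,1\}$, let $z^{J,\varepsilon}$ be the indicator vector of $\{c:\bigoplus_{j\in J}c_j=\varepsilon\}$. Write $|x|$ for Hamming weight. Define $\gamma(x,y,z)$ by the following table, and leave it undefined elsewhere.

| Rule | Condition | Value |
|---|---|---|
| (1) | $x=\mathbf 0$ | $\bigvee_c(y_c\wedge z_c)$ |
| (2) | $z=\mathbf 1$ | $\bigvee_i x_i\vee\bigvee_c y_c$ |
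| (3) | $z=\mathbf 0$ | $0$ |
| (4) | $y=\mathbf 0,\ z=z^{J,\varepsilon},\ \lvert x\rvert=d/2+1$ | $1$ |
| (5) | $y=\mathbf 0,\ z=z^{J,0},\ \lvert x\rvert=d/2,\ x\notin A_J$ | $1$ |

Rules (1)–(3) are adapted from the function used in [Ila20, GR24]. They agree where they overlap, and they do not overlap (4) or (5). By (1) and (2), for each variable there is a point where raising that variable changes $\gamma$ from 0 to 1. In particular, $\gamma$ is sensitive.

For every labeling $\lambda$, the monotone read-once formula
$$W_\lambda=\bigvee_c\Big(z_c\wedge\Big(y_c\vee\bigvee_{i:\lambda(i)=c}x_i\Big)\Big)$$
satisfies (1)–(3).

**Lemma 5.** Every read-once formula $\Phi$ satisfying (1)–(3) computes some $W_\lambda$.

*Proof.* The formula depends on every variable, so each gate depends on both arguments. Up to negations, each gate is therefore an AND or an XOR.

Suppose that fixing all but two variables leaves a function that depends on both. Up to negations, that function is the operation at their lowest common ancestor. If $\Phi$ is monotone, it is exactly that operation.

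Call the $x_i$ and $y_c$ *data variables*. Rules (1) and (2) give the following restrictions, where all unmentioned variables are set to 0.

- Any two data variables give their OR, on setting $z=\mathbf 1$.
- For $c\ne c'$, the pair $z_c,z_{c'}$ gives their OR, on setting $y_c=y_{c'}=1$.
- For $c\ne c'$, the pair $y_c,z_{c'}$ gives their OR, on setting $z_c=y_{c'}=1$.
- The pair $y_c,z_c$ gives their AND.

So an XOR-type gate must have a subformula $\Phi_x$ containing only $x$-variables on one side, and a subformula $\Phi_z$ containing only $z$-variables on the other. Obtain $x^*$ from $\mathbf 0$ by changing variables of $\Phi_x$ so that its value flips. Obtain $z^*$ from $\mathbf 1$ in the same way, using $\Phi_z$. Then
$$\Phi(x^*,\mathbf 0,\mathbf 1)=\Phi(\mathbf 0,\mathbf 0,z^*).$$
The left side is 1 by (2), and the right side is 0 by (1). Hence there is no XOR-type gate.

Push negations to the leaves. Each variable can raise the value of $\Phi$, so no leaf is negated and $\Phi$ is monotone. Call two variables *joined* if their lowest common ancestor is an AND. By the list above, no two data variables are joined, no two $z$-variables are joined, and $y_c$ is joined to $z_{c'}$ exactly when $c=c'$.

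Write $\Phi$ as an OR of terms, each of which is a leaf or has an AND at its root. The variables $y_c$ and $z_c$ lie in the same term. By (3), no $x_i$ is a term by itself. So every term has an AND at its root.

All pairs across that AND are joined. Thus one side contains only $z$-variables and the other only data variables. If $z_c$ is on the first side, then $y_c$ is on the second. It follows that the first side is $z_c$ alone, and the second side is an OR of $y_c$ and some $x$-variables. This is the form of $W_\lambda$. ∎

*Proof of Proposition 4.* View strings in $\{0,1\}^d$ as subsets of $[d]$. Then $W_\lambda(x,\mathbf 0,z^{J,1})=1$ exactly when $x$ meets $T_J$. Likewise, $W_\lambda(x,\mathbf 0,z^{J,0})=1$ exactly when $x$ meets the complement of $T_J$.

Rule (4) therefore says that $T_J$ and its complement both have size at least $d/2$, that is, $|T_J|=d/2$. Given this, rule (5) says that $T_J\in A_J$. So $W_\lambda$ agrees with $\gamma$ if and only if $\lambda$ is good. Lemma 5 and §3.1 finish the proof. ∎

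## 4. From a partial function to a few total functions

Let $\gamma$ be as in Proposition 4, and rename all its variables $x_1,\dots,x_n$. For $a,b\in\{0,1\}^n$, define the subcube
$$\operatorname{Box}(a,b)=\{x:\ x_i\vee a_i=1\text{ and }x_i\wedge b_i=0\text{ for all }i\}.$$
Every subcube has this form. Coordinate $i$ is free when $a_i=1$ and $b_i=0$. Define
$$h(a,b)=1\iff\emptyset\ne\operatorname{Box}(a,b)\subseteq\operatorname{dom}\gamma.$$
This function is total and nonconstant.

Introduce three more variables $u,p,q$, and call $x_1,\dots,x_n,u,p,q$ the *private variables*. Let $\mathcal A$ be the set of the following *helper functions*, where $i\in[n]$:
$$\alpha_i=u\wedge a_i,\qquad\beta_i=x_i\vee\alpha_i,\qquad\delta_i=x_i\wedge b_i,$$
$$P_i=h\wedge\beta_1\wedge\dots\wedge\beta_i,\qquad Q_i=\delta_1\vee\dots\vee\delta_i,$$
$$P=P_n\wedge p,\qquad Q=Q_n\vee q.$$
There are $O(n)$ helpers, and they have three properties.

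- **(H1)** They can be ordered so that each is the AND or OR of two functions among the variables, $h$, and earlier helpers.
- **(H2)** Each is identically 0 when all private variables are 0. In particular, no helper is the negation of another.
- **(H3)** Each depends on at least two variables.

If $P=1$ and $Q=0$, then $h(a,b)=1$ and $x\in\operatorname{Box}(a,b)$, so $\gamma(x)$ is defined. The following *target* is therefore a total function:
$$t=\begin{cases}0&\text{if }P=0,\\ 1&\text{if }P=Q=1,\\ \gamma(x)&\text{if }P=1,\ Q=0.\end{cases}$$
It is nonconstant, and $t=(W(x)\vee Q)\wedge P$ for every total extension $W$ of $\gamma$.

**Lemma 6.** Let $\mathcal F$ be any family of nonconstant functions that contains $h$ and does not involve the private variables. Then:

- **(a)** $C(\mathcal F\cup\mathcal A)=C(\mathcal F)+|\mathcal A|$.
- **(b)** In the Yes case, $C(\mathcal F\cup\mathcal A\cup\{t\})\le C(\mathcal F)+|\mathcal A|+n+1$.
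- **(c)** In the No case, $C(\mathcal F\cup\mathcal A\cup\{t\})\ge C(\mathcal F)+|\mathcal A|+n+2$.

*Proof.* The upper bound in (a) follows from (H1). For (b), a monotone read-once extension $W$ has $n-1$ gates, and two more gates give $t$.

For the lower bounds, take an optimal circuit for the family in question. By (H2) and (H3), the outputs for the helpers read $|\mathcal A|$ distinct gates. Turn each of these gates into a new input node by removing its incoming wires. This lowers the size by at least $|\mathcal A|$.

Call the new input nodes and the private variables *sources*. Call an assignment *honest* if each new input node gets the value that its gate had in the original circuit. On honest assignments, all outputs are still correct.

When the private variables are 0, the honest values of all sources are constants, by (H2). Fixing the sources to these constants leaves a circuit for $\mathcal F$. This proves (a). To prove (c), we show that this substitution deletes at least $n+2$ further gates.

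In the circuit with the new input nodes, let $T$ be the subcircuit of all nodes with a path to the output node for $t$. We first show that $T$ contains at least $n+2$ sources.

Fix $i$. Choose $a,b$ so that $\operatorname{Box}(a,b)$ consists of two points of $\operatorname{dom}\gamma$ that differ only in coordinate $i$ and have different values. Take $x$ in this box, $u=p=1$ and $q=0$. Then $P=1$, $Q=0$ and $t=\gamma(x)$.

- Flipping $x_i$ changes $t$. It changes no helper, since $\alpha_i=1$ and $b_i=0$. So $T$ contains $x_i$.
- At the point with $\gamma(x)=1$, flipping $p$ changes $t$ and no helper other than $P$. So $T$ contains $p$ or the source for $P$.
- At the point with $\gamma(x)=0$, flipping $q$ changes $t$ and no helper other than $Q$. So $T$ contains $q$ or the source for $Q$.

Suppose $T$ has an input node that is not a source. Apply Lemma 3 to the single-output circuit $T$, with $U$ its set of sources. At least $n+2$ gates are touched, and the substitution deletes them.

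Otherwise, the substitution deletes every gate of $T$. Let $T$ have $\sigma\ge n+2$ inputs and $z$ gates. Every node except the root feeds a gate of $T$, so $2z\ge\sigma+z-1$. If $z\le n+1$, then $\sigma=n+2$ and equality holds. In that case $T$ is a read-once formula. Its leaves are $x_1,\dots,x_n$, one source for $p$ or $P$, and one source for $q$ or $Q$.

For any $x\in\operatorname{dom}\gamma$, choose $\operatorname{Box}(a,b)=\{x\}$, $u=p=1$ and $q=0$. Then $p=P=1$, $q=Q=0$ and $t=\gamma(x)$. So the last two leaves have honest values that do not depend on $x$. Fixing them gives a read-once formula that agrees with $\gamma$, which is impossible in the No case. Hence $z\ge n+2$. ∎

## 5. Packing several outputs into one

For even $\ell$ and variables $Y=(y_1,\dots,y_\ell)$, define the *chain*
$$K(w;Y)=\big(\cdots(((w\vee y_1)\wedge y_2)\vee y_3)\cdots\big)\wedge y_\ell.$$
Call $y_i$ odd or even according to $i$. An odd variable is *neutral* when it is 0, and an even variable is *neutral* when it is 1. A variable that is not neutral is *active*.

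If all variables are neutral, then $K=w$. Otherwise, the active variable of largest index determines $K$. The value is 1 if that variable is odd, and 0 if it is even. In the latter case we call the assignment *off*. Every assignment with $y_\ell=0$ is off.

**Theorem 7 (Packing).** Let $f,g_1,\dots,g_m$ be nonconstant functions of variables $X$, and let $\pi_1,\dots,\pi_m$ be positive integers, called *prices*. Let $Y_1,\dots,Y_m$ be disjoint tuples of new variables, of lengths $\ell_j=58(\pi_j+1)$. Put
$$F=f\oplus\bigvee_{j=1}^mK(g_j;Y_j),\qquad L=\sum_{j=1}^m(\ell_j+1).$$
Then
$$C(F)\le L+C(\{f,g_1,\dots,g_m\})+3$$
and
$$C(F)\ge L+\min_{S\subseteq[m]}\Big(C(\{f\}\cup\{g_j:j\in S\})+\sum_{j\notin S}\pi_j\Big).$$

Informally, a circuit for $F$ must either compute $g_j$ or pay its price.

*Proof.* For the upper bound, the chains cost $\sum_j\ell_j$, their OR costs $m-1$, and the XOR costs at most 4 in every measure.

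For the lower bound, we remove the chains one at a time. Put
$$F_j=f\oplus\bigvee_{i\ge j}K(g_i;Y_i),$$
so that $F_1=F$ and $F_{m+1}=f$. For $S\subseteq[j-1]$, a *$(j,S)$-circuit* has inputs $X,Y_j,\dots,Y_m$ and the following outputs:

- a main output that computes $F_j$;
- for each $i\in S$, a side output that equals $g_i(X)$ whenever $Y_j,\dots,Y_m$ are all off.

All these outputs are nonconstant.

**Claim.** From a $(j,S)$-circuit $\Gamma$ of size $s$, with $j\le m$, one can obtain either

- a $(j+1,S)$-circuit of size at most $s-(\ell_j+1)-\pi_j$, or
- a $(j+1,S\cup\{j\})$-circuit of size at most $s-(\ell_j+1)$.

Apply the Claim $m$ times, starting from an optimal circuit for $F$. The final circuit computes $f$ and all $g_j$ with $j\in S$, which gives the lower bound.

To prove the Claim, write $Y,\ell,\pi,g$ for $Y_j,\ell_j,\pi_j,g_j$. We may assume that every gate of $\Gamma$ has a path to an output node. We use the following consequence of the definition.

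> **(∗)** Let $\Gamma'$ be a circuit on $X,Y_{j+1},\dots,Y_m$, possibly containing constants. Suppose that for each assignment to these variables there is an off assignment to $Y$ on which $\Gamma$ has the same outputs as $\Gamma'$. Then $\Gamma'$ is a $(j+1,S)$-circuit. In particular, its outputs are nonconstant.

The off assignment in (∗) may depend on the other variables. Taking $Y=\mathbf 0$ shows that no output node of $\Gamma$ is $Y$-pure. Also, $F_j$ depends on every variable of $Y$, so each has fan-out at least one.

**Step 1: counting subfunctions.** For $Z\subseteq Y$, a *$Z$-subfunction* is a function obtained from $F_j$ by fixing the variables in $Z$.

> **(†)** If $|Z|=2$, or if all variables of $Z$ have the same parity, then there are at least $|Z|+1$ distinct $Z$-subfunctions.

To see this, turn the later chains off, so that $F_j=f\oplus K(g;Y)$. Consider the all-neutral assignment to $Z$ and the $|Z|$ assignments with exactly one active variable.

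With $Y\setminus Z$ neutral, the all-neutral assignment gives $K=g$, which is nonconstant. The others give constant $K$, and active variables of different parity give different constants.

It remains to separate the assignments that activate $y_i$ and $y_{i'}$, where $i<i'$ have the same parity. In this case $y_{i+1}\notin Z$. Activate $y_{i+1}$ and leave the rest of $Y\setminus Z$ neutral. The last active variable is then $y_{i+1}$ for the first assignment and $y_{i'}$ for the second, so the values of $K$ differ. This proves (†).

**Step 2: light variables.** Call $y\in Y\setminus\{y_\ell\}$ *light* if it has fan-out exactly one, and let $G_y$ be the gate it feeds.

These gates are distinct. If two light variables fed the same gate, they would influence $F_j$ through a single bit. They would then give at most two subfunctions, contrary to (†). Let $\mathcal G$ be the set of the gates $G_y$.

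For each light $y$ there is a constant $c_y$ such that, whatever the other argument of $G_y$ is, some value of $y$ makes $G_y=c_y$. Indeed, the operation of $G_y$ depends on $y$. So for one value of the other argument, both results are attainable. Take $c_y$ to be a result attainable for the remaining value.

Define the *forced circuit* by replacing every $G_y$ with $c_y$ and setting the non-light variables of $Y$ to 0. Given any assignment to the variables outside $Y$, we can choose the light variables, in the topological order of their gates, so that every $G_y$ equals $c_y$. The resulting assignment to $Y$ is off, because $y_\ell=0$.

By (∗), the forced circuit is a $(j+1,S)$-circuit. In particular, **no gate of $\mathcal G$ is an output node**.

**Step 3: runs.** Say that $G_y$ *links* to $G_{y'}$ if $G_y$ has fan-out one and feeds $G_{y'}$. Each gate of $\mathcal G$ has at most one outgoing link and at most one incoming link. A *run* is a sequence of gates of $\mathcal G$, each of which links to the next. The maximal runs partition $\mathcal G$.

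Consider a run, and let $Z$ be its set of light variables. Its first gate reads a variable of $Z$ and one other node $v$. By acyclicity, no variable of $Z$ has a path to $v$.

For each assignment $\rho$ to $Z$, the last gate of the run computes $\sigma_\rho(v)$, where $\sigma_\rho$ is one of the four unary Boolean functions. Every path from $Z$ to an output node passes through this last gate. Therefore
$$F_j=\Psi\big(\sigma_\rho(v),\ \text{variables outside }Z\big)\tag{6}$$
for a function $\Psi$ that does not depend on $\rho$. So there are at most four $Z$-subfunctions. By (†), **every run of four gates has both an odd and an even variable**.

We now distinguish three cases.

**Case A: at least $\pi+1$ variables of $Y$ have fan-out at least two.**

Set $Y=\mathbf 0$. By Lemma 3, this deletes at least $\ell+\pi+1$ gates. By (∗), the result is a $(j+1,S)$-circuit.

**Case B: Case A fails, and there is no run of eight gates.**

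Put $\mu=|\mathcal G|$. Then $\mu\ge\ell-1-\pi=57(\pi+1)$, and there are at least $\mu/7$ maximal runs.

Each gate of $\mathcal G$ receives at most one wire from $\mathcal G$. So the wires within $\mathcal G$ form a forest, in which the children of a gate are the gates of $\mathcal G$ that it feeds. Call a gate of $\mathcal G$ an *exit* if it feeds a gate outside $\mathcal G$, and let $e$ be the number of exits.

Every leaf of the forest is an exit, since it is not an output node but has a path to one. Hence there are at most $e$ leaves, and so at most $e$ gates with two or more children.

The last gate of a maximal run is an exit or has at least two children, since otherwise it would link to its only child. Thus $\mu/7\le2e$. As gates have fan-in two, the exits feed at least $e/2\ge\mu/28$ distinct gates outside $\mathcal G$.

Passing to the forced circuit deletes these gates and all of $\mathcal G$. The number deleted is at least
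$$\tfrac{29}{28}\,\mu\ \ge\ \tfrac{29\cdot57}{28}(\pi+1)\ \ge\ 59(\pi+1)\ =\ \ell+1+\pi.$$

**Case C: there is a run of eight gates.**

Use the notation of Step 3 for this run. Its set $Z$ contains an odd variable and at least two even variables.

*The node $v$ computes $g$ or $\neg g$.* Let $\rho_*$ be the all-neutral assignment to $Z$. Let $\rho_0$ activate just one even variable, and let $\rho_1$ activate just one odd variable.

Set $Y\setminus Z$ neutral. Take any value of $X$ and any off assignments to the later chains. Under $\rho_0$, $\rho_1$ and $\rho_*$, the value of $F_j$ is $f$, $f\oplus1$ and $f\oplus g$ respectively.

At this point the unary function $\Psi(\,\cdot\,,\dots)$ in (6) takes both values, so it is the identity or negation. Consequently
$$\sigma_{\rho_0}(v)\ne\sigma_{\rho_1}(v)\qquad\text{and}\qquad g(X)=\sigma_{\rho_*}(v)\oplus\sigma_{\rho_0}(v).\tag{7}$$
The unary function $\tau=\sigma_{\rho_*}\oplus\sigma_{\rho_0}$ does not depend on the point chosen. Since $g$ is nonconstant, $\tau$ is the identity or negation, and $v$ takes both values on these points. In particular, $v\notin Y$.

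Add a side output that reads $\tau(v)$. It equals $g$ whenever $Y\setminus Z$ is neutral and the later chains are off.

*The run can be replaced by a constant.* Take even variables $y_i,y_{i'}\in Z$ with $i<i'$. Make $y_{i'}$ active, and make every variable of $Y$ other than $y_i$ and $y_{i'}$ neutral. This assignment is off for both values of $y_i$.

Choose $y_i$, depending on the variables outside $Y$, so that $G_{y_i}=c_{y_i}$. Each later gate of the run reads only the previous gate and a fixed variable. So the last gate takes a fixed value $c^*$.

Now delete the first seven gates of the run and the variables $Z$, and turn the last gate into a new input node $y^*$. Fix $y^*=c^*$ and fix $Y\setminus Z$ to be neutral. By (∗), the old outputs are those of a $(j+1,S)$-circuit. The value of $v$ is unaffected by the change to the run. With the new output, we therefore have a $(j+1,S\cup\{j\})$-circuit.

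*Counting gates.* Removing the run saves eight gates. Before fixing the constants, apply Lemma 3 with $U=(Y\setminus Z)\cup\{y^*\}$. Its hypotheses hold for the following reasons.

- Every remaining gate has a path to an output node. A path that used to enter the run passed through $v$, which is now an output node.
- No output node is $U$-pure, because all outputs remain nonconstant when $U$ is fixed.

Each of the $\ell-7$ nodes of $U$ has positive fan-out. Indeed, the run read no variable of $Y\setminus Z$, and its last gate was not an output node. So fixing $U$ deletes at least $\ell-7$ more gates, for a total of $\ell+1$.

*Counting negations in measure 3.* The only possible new negated node is $v$, and this can happen only if $\tau$ is negation.

Suppose all wires into the run are positive. Then $\sigma_\rho(v)$ is monotone in both $\rho$ and $v$. We have $\rho_0\le\rho_1$, and the first part of (7) holds for both values of $v$. This forces $\sigma_{\rho_0}\equiv0$. So $\tau=\sigma_{\rho_*}$ is monotone and is not negation.

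Thus, if $\tau$ is negation, some wire into the run is negative. If that wire comes from $v$, then $v$ was already negated. Otherwise it comes from a variable of $Z$ or from one of the first seven gates. That negated node has been deleted, which pays for negating $v$.

The size therefore falls by at least $\ell+1$ in every measure. This proves the Claim and the theorem. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Construct $\gamma$ on $n$ variables by Proposition 4, and construct $h(a,b)$ as in Section 4.

Put $R=\Delta+3$. Make $R$ copies of the helpers and the target. All copies share $a$, $b$ and $h$, and each copy has its own private variables. Let $g_1,\dots,g_m$ list all the helpers and targets. Give each helper price 1 and each target price $n+2$.

Apply Theorem 7 with $f=h$ to obtain $F$ and $L$, and set
$$\theta=L+R\,(|\mathcal A|+n+1)+3.$$
The prices sum to $O(Rn)$, so $F$ has $O(Rn)$ variables. Both truth tables and $\theta$ can be computed directly in time $2^{O(Rn)}=(M\cdot2^{2^k})^{O(\Delta)}$.

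Suppose $G$ has a $k$-clique. Applying Lemma 6(b) to one copy at a time gives
$$C(\{h,g_1,\dots,g_m\})\le C(h)+R\,(|\mathcal A|+n+1).$$
Theorem 7 then gives $C(F)\le C(h)+\theta$.

Suppose $G$ has no $k$-clique. Take any $S\subseteq[m]$, and say it omits $\eta$ helpers and $\kappa$ targets. By (H1), the omitted helpers can be added to a circuit for $\{h\}\cup\{g_j:j\in S\}$ at a cost of one gate each. The resulting circuit computes $h$, all the helpers, and $R-\kappa$ targets.

Apply Lemma 6 to one copy at a time, using (c) if its target is present and (a) if it is not. This gives
$$C(\{h\}\cup\{g_j:j\in S\})+\eta\ \ge\ C(h)+R|\mathcal A|+(R-\kappa)(n+2).$$
The omitted prices sum to $\eta+\kappa(n+2)$. Since $S$ was arbitrary, Theorem 7 gives
$$C(F)\ \ge\ L+C(h)+R\,(|\mathcal A|+n+2)\ =\ C(h)+\theta+\Delta.\qquad∎$$

*Proof of Corollary 2.* An algorithm for MCSP computes $C(h)$ and $C(F)$ by binary search.

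(a) If MCSP is in P, then Theorem 1 with $\Delta=1$ decides $k$-Clique in time $2^{O(2^k)}M^{O(1)}$. Since $k$-Clique is W[1]-complete [DF95], this gives FPT = W[1]. For an approximation with constant additive error $e\in\mathbb N$, use $\Delta=4e+1$.

(b) Given a graph on $[q]\times[q]$, split the rows into $k=\lceil\log_2q\rceil$ nonempty groups of at most $\lceil q/k\rceil$ rows each. Build a new graph whose vertices are the cliques that have one vertex in each row of a single group. Join two such cliques if they belong to different groups and their union is a clique.

The new graph has at most $k\,q^{\lceil q/k\rceil}=2^{O(q)}$ vertices. It has a $k$-clique exactly when the original instance is positive. Theorem 1 produces truth tables of length $N=2^{\Theta(q)}$ in time $2^{O(q)}$. An $N^{o(\log\log N)}$-time algorithm for MCSP would therefore decide the original instance in time $2^{o(q\log q)}$. ∎
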